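\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\newcommand{\Sc}{\mathrm{Sc}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Om}{\Omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\na}{\nabla}
\newcommand{\om}{\omega}
\newcommand{\ka}{\kappa}
\newcommand{\lan}{\langle}
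\newcommand{\ran}{\rangle}

\begin{document}

\title[Condensation sets of CMC hypersurfaces]{Equilibrium conditions for condensation sets of embedded hypersurfaces with large constant mean curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In a closed Riemannian manifold, embedded hypersurfaces whose constant mean curvatures tend to infinity condense on a compact set. Mahmoudi, Mazzeo and Pacard, and later Butscher and Mazzeo, asked which sets arise. We prove that every condensation set carries a non-trivial pair, made of a positive semidefinite tension and a mass, that is in equilibrium under the gradient of the scalar curvature. We also prove a barrier principle at each of its points. No bound on area, second fundamental form or topology is assumed.

For curves, these necessary conditions match the known gluing constructions. A smooth arc on which connected hypersurfaces condense at the natural scale is either a geodesic or a hanging chain. For single strings of spheres, the chain equation is the one that Butscher used as a sufficient condition.
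\end{abstract}
\maketitle

\section{Introduction}

This paper determines equations that every limit of embedded hypersurfaces with diverging constant mean curvature must satisfy. The results hold in any closed Riemannian manifold of dimension $N\ge3$.

As far as we know, they are the first necessary conditions for condensation sets of positive dimension that need no a priori curvature bound. In particular, they cover the regime in which bubbling occurs.

\subsection{The condensation problem: motivation and state of the art}
By Alexandrov's theorem \cite{Al}, the closed connected embedded hypersurfaces of $\RR^N$ with constant mean curvature (CMC) are spheres. A Riemannian manifold is almost Euclidean at the scale $r$ of a hypersurface with large mean curvature $1/r$, and yet it may contain many such hypersurfaces that are far from spherical.

Ye \cite{Ye} built CMC spheres shrinking to a non-degenerate critical point of the scalar curvature $\Sc$; see also \cite{PX}. Mazzeo and Pacard \cite{MaP} built CMC tubes around non-degenerate closed geodesics, and Mahmoudi, Mazzeo and Pacard \cite{MMP} did so around non-degenerate minimal submanifolds. Butscher and Mazzeo \cite{BM} found that $\na\Sc$ can balance the forces exerted by the small necks in a string of spheres. Butscher \cite{Bu} then glued such strings along networks of curves that need not be geodesics. Up to normalisation, his curves solve
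\begin{equation}\label{eq:butscher}
\na_{\dot\ga}(f\dot\ga)=-\na\Sc,\qquad f>0,
\end{equation}
together with vertex conditions and a non-degeneracy condition.

Much less is known in the converse direction. Rosenberg \cite{Ro} showed that, for $N=3$ and $r$ small, the surface bounds a domain of inradius $O(r)$. Concentration at a single point was studied in \cite{Ye,Dr,La}. For limits of positive dimension, the closest result to ours is in \cite{MaP}: a smooth limit is minimal under geometric assumptions that include the bound $C/r$ on the second fundamental form. The necks of \cite{BM,Bu} violate that bound. The problem of describing the possible condensation sets is raised in \cite[Section 1]{MMP}, and is the central question of \cite{BM,Bu}.

\subsection{From soap bubble stability to condensation}
Our starting point is the method by which Gon\c{c}alves da Silva and Poggesi \cite{GP}, following Magnanini and Poggesi \cite{MP}, obtain linear stability for the soap bubble theorem. In that method, Reilly's identity \cite{Re} for the torsion function $u$ shows that the centre map $x-\na u$ is nearly constant. This information is then fed back, with Minkowski's identity, to replace a square root by a linear rate.

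We follow the same scheme, with three changes. Minkowski's identity is replaced by an identity valid for all vector fields, which is an exact counterpart of the approximate flux formula of \cite{BM}. The feedback in \cite{GP} uses Poincar\'e and trace inequalities, whose constants blow up under bubbling (for which see \cite{CM,Po}); here it is done by a pointwise estimate. Finally, Reilly's identity only gives the sign of the trace of the relevant tensor, and we need its sign in every direction. We obtain this from an infinitesimal Steiner symmetrisation along geodesic chords, localised by the centre map. For continuous Steiner symmetrisation in $\RR^N$ see \cite{Br}, and for the flux of embedded CMC surfaces in $\RR^3$ see \cite{KKS}.

\subsubsection{Main results}
Throughout, $(M,g)$ is a smooth closed connected Riemannian manifold of dimension $N\ge3$. If $\Om\subset M$ is open, with smooth non-empty boundary $\Ga$ and outer unit normal $\nu$, its mean curvature is $\cM=\frac1{N-1}\dv_\Ga\nu$.

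We say that the hypersurfaces $\Ga_j=\partial\Om_j$ \emph{condense} on a compact set $K$ if $\cM\equiv1/r_j$ on $\Ga_j$, $r_j\to0^+$, and $\Ga_j\to K$ in the Hausdorff distance.\footnote{A closed connected embedded hypersurface with large constant mean curvature always bounds such a domain. If it did not separate $M$, a lift would split an infinite cyclic cover into two non-compact pieces. The mean convex one would have finite inradius, by the argument of Lemma \ref{lem:P}, which is absurd.} A \emph{tension} is a Radon measure $T$ with values in the positive semidefinite symmetric $2$-tensors; compare the generalised varifolds of \cite{AS}. For a non-negative measure $\mu$, the equation
\begin{equation}\label{eq:balance}
\dv T+\mu\,\na\Sc=0
\end{equation}
means that $\int\lan\na X,dT\ran=\int\lan X,\na\Sc\ran\,d\mu$ for every smooth vector field $X$.

Our first theorem says that \eqref{eq:balance} always holds. The regime is decided by the Heintze--Karcher deficit
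\[
\delta_j:=\frac{r_j|\Ga_j|}{N|\Om_j|}-1 .
\]

\begin{thm}[Balance law for condensation sets]\label{thm:balance}
Let $\Ga_j$ condense on $K$. Along a subsequence, one of the following holds.

(i) $|\delta_j|/r_j^2\to\infty$, and $K$ supports a tension $T\ne0$ with $\dv T=0$.

(ii) $\delta_j/r_j^2$ is bounded, the normalised volume measures of $\Om_j$ converge to a probability measure $\mu$ on $K$, and $K$ supports a tension $T$ satisfying \eqref{eq:balance}.
\end{thm}

A light part of $K$ attached to a heavy one may be invisible to $T$ and $\mu$. Our second theorem applies at every point of $K$. Its form is modelled on the maximum principle in \cite{Wh}.

\begin{thm}[Barrier principle]\label{thm:barrier}
Let $\Ga_j$ condense on $K$, let $p\in K$, and let $\phi$ be smooth near $p$ with $\na^2\phi(p)>0$. If $\phi|_K$ has a local maximum at $p$, then
$\lan\na\phi,\na\Sc\ran(p)\ge0$.
\end{thm}

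For curves we adopt the definition of condensation in \cite{Bu}, which also requires that
\begin{equation}\label{eq:tube}
\Ga_j\subset\{x:\dist(x,K)\le L_jr_j\},\qquad \sup_jL_j<\infty .
\end{equation}

\begin{thm}[Condensation on a curve]\label{thm:curve}
Let $\Ga_j$ be connected, condense on $K$ and satisfy \eqref{eq:tube}. Suppose that, in some open set, $K$ is a smooth embedded open arc $\ga:I\to M$, parametrised by arc length. Then either $\ga$ is a geodesic, or
\begin{equation}\label{eq:chain}
\na_{\dot\ga}(f\dot\ga)=-\Theta\,\na\Sc\quad\text{a.e. in }I
\end{equation}
for a locally Lipschitz function $f\ge0$ and a bounded function $\Theta\ge1$. If $L_j\to1$, the second alternative holds with $\Theta\equiv1$ and $f=c-\Sc$ for a constant $c$. In that case $\ga$ is a reparametrised geodesic of $(c-\Sc)^2g$ wherever $f>0$.
\end{thm}

\begin{cor}[Networks]\label{cor:net}
Let $\Ga_j$ be connected, condense on $K$ and satisfy \eqref{eq:tube}. Suppose that $K$ is a finite union of smooth compact embedded arcs that meet only at their end points. Then the edges carry functions $f\ge0$ such that $\sum_if_i(0)\dot\ga_i(0)=0$ at each vertex, the sum being over the edges issuing from it, and one of the following holds.

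(i) The functions $f$ are constants, not all zero, and the edges with $f>0$ are geodesics.

(ii) Every edge satisfies \eqref{eq:chain}, with $\Theta$ as in Theorem \ref{thm:curve}.

In both cases, at a free end $\ga(0)$ the vector $\na\Sc$ is a non-positive multiple of $\dot\ga(0)$.
\end{cor}

\begin{rem}
(i) The proof of Theorem \ref{thm:curve} shows that, unless $\ga$ is a geodesic, all blow-ups of $\Om_j$ along $\ga$ at scale $r_j$ are unions of unit balls. The function $\Theta$ is the average number of balls per length $2r_j$. For single strings, equation \eqref{eq:butscher} and the leading order vertex conditions of \cite{Bu} are thus necessary, with non-strict inequalities, unless the geodesic alternative occurs.\footnote{Our sign agrees with the end point condition in \cite{Bu}. The monotonicity assumptions on $\Sc$ in the arXiv version of \cite{BM} appear to be stated with the opposite sign. No proof below relies on these two papers.}

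(ii) If $K$ is a smooth submanifold, the argument for \eqref{eq:oncurve} below shows that $T$ is tangent to $K$. The normal part of \eqref{eq:balance} then reads $\lan T,\mathrm{II}_K\ran+\mu(\na\Sc)^\perp=0$. This is the minimal submanifold equation when $\mu=0$ and $T$ is a positive multiple of the induced metric.

(iii) Our results are necessary conditions. We do not claim that every solution of \eqref{eq:balance} comes from a condensing sequence.
\end{rem}

\subsection{Organisation of the paper}
Section \ref{sec:prelim} collects bounds for the torsion function. Section \ref{sec:identities} contains the integral identities and the linear estimate. Section \ref{sec:positivity} proves that the tension is asymptotically non-negative, which is the main step. Theorems \ref{thm:balance}, \ref{thm:barrier} and \ref{thm:curve} are proved in Sections \ref{sec:balance}, \ref{sec:barrier} and \ref{sec:curve}.

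\section{Setting and background results}\label{sec:prelim}

\subsection{On admissible domains}
We call $\Om$ \emph{$r$-admissible} if $\cM\ge1/r$ on $\Ga$. In Sections \ref{sec:prelim}--\ref{sec:positivity}, $\Om$ is $r$-admissible, $r$ is smaller than a constant depending on $(M,g)$, and all constants, including those in $O(\cdot)$, depend only on $(M,g)$. Integrals over $\Om$ and $\Ga$ are taken with respect to volume and area. We write $g_\Ga=g-\nu\otimes\nu$, and $A^s$ for the closed $s$-neighbourhood of a set $A$. We fix $\lambda>0$ with $\Ric\ge-\lambda g$.

If $\cM\equiv1/r$, the first variation formula gives
\begin{equation}\label{eq:firstvar}
r\int_\Ga\lan g_\Ga,\na X\ran=(N-1)\int_\Om\dv X
\end{equation}
for all smooth $X$. In that case the monotonicity formula \cite[\S17]{Si}, applied after an isometric embedding of $M$, also gives
\begin{equation}\label{eq:density}
|\Ga\cap B_s(x)|\ge c\,s^{N-1}\qquad\text{for }x\in\Ga,\ 0<s\le r .
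\end{equation}

\subsection{On the torsion problem and its $P$-function}
Let $u<0$ be the solution of
\[
\Delta u=N\ \text{ in }\Om,\qquad u=0\ \text{ on }\Ga,
\]
and let $E:=\na^2u-g$, which is trace-free. We use a small modification of Weinberger's $P$-function \cite{We}:
\[
P:=\tfrac12|\na u|^2-(1-4\lambda r^2)u+\tfrac\lambda2u^2,\qquad
Q:=(1+4\lambda r^2)^2+r^2-\frac{2P}{r^2}.
\]
Bochner's formula and the relation $u_{\nu\nu}=N-(N-1)\cM u_\nu$ give
\begin{align}
&\Delta P=|E|^2+F,\qquad F:=\Ric(\na u,\na u)+\lambda|\na u|^2+\lambda N(u+4r^2),\label{eq:DP}\\
&P_\nu=u_\nu\big[(N-1)(1-\cM u_\nu)+4\lambda r^2\big]\quad\text{on }\Ga.\label{eq:Pnu}
\end{align}

\begin{lem}\label{lem:P}
Let $d=\dist(\cdot,\Ga)$. In $\overline\Om$ we have
\[
d\le2r,\qquad |u|\le2rd\le4r^2,\qquad|\na u|\le r(1+4\lambda r^2),\qquad 0\le F\le Cr^2,\qquad r^2\le Q\le2,
\]
and
\begin{equation}\label{eq:Q}
Q=1-\frac{|\na u|^2-2u}{r^2}+O(r^2),\qquad r|\na Q|\le C(|E|+r^2).
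\end{equation}
On $\Ga$ we have
\begin{equation}\label{eq:Qbdry}
|r-u_\nu|\le CrQ,\qquad rQ\le4(r-u_\nu)+Cr^2u_\nu .
\end{equation}
\end{lem}

\begin{proof}
Along a geodesic that minimises the distance to $\Ga$, the function $h=\Delta d$ satisfies $h(0)\le-(N-1)/r$ and $h'\le\lambda-h^2/(N-1)$. For small $r$ this gives $h'\le-h^2/(2N-2)$. Hence $d\le2r$, and $\Delta d\le-(N-1)/r$ in the sense of distributions. Thus $u+2rd$ is superharmonic, and $|u|\le2rd$.

It follows that $F\ge0$, so $P$ attains its maximum on $\Ga$. At that point $P_\nu\ge0$ and $u_\nu>0$, so $u_\nu\le r(1+4\lambda r^2)$ by \eqref{eq:Pnu}. Therefore $|\na u|^2\le2P\le r^2(1+4\lambda r^2)^2$ everywhere. The bounds on $F$ and $Q$ follow, and so does \eqref{eq:Q}, because $\na P=E\na u+\lambda(4r^2+u)\na u$.

On $\Ga$, put $x=u_\nu/r$, so that $Q=1-x^2+O(r^2)$. Then $|1-x|\le|1-x^2|\le CQ$. Moreover $Q\le2(1-x)+Cr^2\le2(1-x)+Cr^2(x+Q)$, and the last term can be absorbed.
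\end{proof}

We measure the failure of $\Om$ to be a union of balls of radius $r$ by the two measures
\[
\int\chi\,dm:=\int_\Om\chi\,(|E|^2+Q)+r\int_\Ga\chi\,Q,\qquad
\int\chi\,dm_1:=\int_\Om\chi\,(|E|+Q)+r\int_\Ga\chi\,Q .
\]
Since $Q\ge r^2$,
\begin{equation}\label{eq:mlower}
m(A)\ge r^2|\Om\cap A|+r^3|\Ga\cap A| .
\end{equation}

\section{Fundamental identities and a linear estimate}\label{sec:identities}

For a continuous $2$-tensor field $B$, define
\begin{equation}\label{eq:T}
\cT(B):=\int_\Ga(r-u_\nu)\lan g_\Ga,B\ran-\int_\Om\lan E-u\,\Ric,B\ran .
\end{equation}
The tension $T$ will be a rescaled limit of $\cT$. Since $\tr E=0$,
\begin{equation}\label{eq:trace}
\cT(\chi g)=(N-1)\int_\Ga\chi(r-u_\nu)+\int_\Om\chi u\,\Sc .
\end{equation}
By Lemma \ref{lem:P},
\begin{equation}\label{eq:Tbounds}
|\cT(\chi g)|\le C\int|\chi|\,dm,\qquad|\cT(B)|\le C\int|B|\,dm_1 .
\end{equation}

\begin{thm}[A fundamental identity for condensation]\label{thm:identity}
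If $\cM\equiv1/r$, then for every smooth vector field $X$,
\[
\cT(\na X)=\frac12\int_\Om|u|\,\lan X,\na\Sc\ran .
\]
\end{thm}

\begin{proof}
Let $B=\frac12\mathcal L_Xg$ be the symmetric part of $\na X$. Apply the divergence theorem to $(\tr B)\na u-B\na u$, and integrate by parts once more:
\[
\int_\Ga u_\nu\lan g_\Ga,B\ran=\int_\Om\Big[(N-1)\tr B-\lan E,B\ran+u\,(\dv\dv B-\Delta\tr B)\Big].
\]
Subtracting this from \eqref{eq:firstvar}, we get
\[
\cT(B)=-\int_\Om u\,\big(\dv\dv B-\Delta\tr B-\lan\Ric,B\ran\big).
\]
The bracket is the linearisation of the scalar curvature in the direction $B$ \cite[Theorem 1.174]{Be}. By diffeomorphism invariance it equals $\frac12\lan X,\na\Sc\ran$.
\end{proof}

The next statement is a localised form of Reilly's identity.

\begin{prop}\label{prop:reilly}
For every Lipschitz function $\chi$,
\begin{equation}\label{eq:mean}
\Big|(N+2)\int_\Om\chi|u|-r^2\int_\Om\chi\Big|\le Cr^2\int_\Om\big(|\chi|Q+r|\na\chi|\big).
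\end{equation}
Moreover, there is $C_1>0$ such that, whenever $\chi\ge0$,
\begin{equation}\label{eq:reilly}
\int\chi\,dm\le C_1\cT(\chi g)+C\int_\Om\chi|u|+Cr\int_\Om|\na\chi|\,(|E|+Q).
\end{equation}
\end{prop}

\begin{proof}
For \eqref{eq:mean}, integrate $\dv(\chi u\na u)$ and use $|\na u|^2=r^2+2u+O(r^2Q)$.

Now let $\chi\ge0$, $\mathcal I=r\int_\Ga\chi Q$ and $\mathcal E=r\int_\Om|\na\chi|(|E|+Q)$. By \eqref{eq:Pnu} and \eqref{eq:Qbdry}, $P_\nu\le CrQ$. Hence
\[
\int_\Om\chi|E|^2\le\int_\Om\chi\,\Delta P=\int_\Ga\chi P_\nu-\int_\Om\lan\na\chi,\na P\ran\le C(\mathcal I+\mathcal E).
\]
The field $Q\na u-u\na Q$ has length at most $Cr(|E|+Q)$ and divergence at least $NQ-8\Delta P$. Testing it with $\chi$ gives $\int_\Om\chi Q\le C(\mathcal I+\mathcal E)$. Thus $\int\chi\,dm\le C(\mathcal I+\mathcal E)$. Finally, by \eqref{eq:Qbdry}, the divergence theorem and \eqref{eq:mean},
\[
\mathcal I-4\int_\Ga\chi(r-u_\nu)\le Cr^2\int_\Om\big(N\chi+\lan\na\chi,\na u\ran\big)\le C\int_\Om\chi|u|+Cr^2\int\chi\,dm+C\mathcal E .
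\]
We absorb the term $r^2\int\chi\,dm$ and use \eqref{eq:trace}.
\end{proof}

Reilly's identity bounds $|E|^2$ by $Q$ in an integral sense. The following lemma is the feedback step: away from $\Ga$, the function $Q$ bounds $|E|$ itself.

\begin{lem}\label{lem:feedback}
There is $k\ge2$ such that $|E|\le C\,(r^2/|u|)^k\,Q$ in $\Om$.
\end{lem}

\begin{proof}
Replace $g$ by $r^{-2}g$ and $u$ by $r^{-2}u$. This leaves $|E|$, $Q$ and $F$ unchanged. Now $w:=-u\le4$, $|\na u|\le2$, $d\ge w/2$, the curvature tensor and its derivatives are $O(r^2)$, and $-\Delta Q=2|E|^2+2F$.

Fix $x\in\Om$ and let $s=w(x)/16$, so that $B_{8s}(x)\subset\Om$. By the weak Harnack inequality \cite[Theorem 8.18]{GT}, the mean of $Q$ on $B_{4s}(x)$ is at most $CQ(x)$. Testing the equation for $Q$ with a cut-off, we see that the mean of $|E|^2$ on $B_{2s}(x)$ is at most $Cs^{-2}Q(x)$. Commuting derivatives gives $|\Delta E|\le Cr^2(1+|E|)$. Since $r^2\le Q$, interior estimates yield $|E|+s|\na E|\le Cs^{-1}Q(x)^{1/2}$ on $B_s(x)$. So $|\Delta Q|+s|\na\Delta Q|\le Cs^{-2}Q(x)$ there. By Schauder estimates we conclude that, in $\Om$,
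\begin{equation}\label{eq:interior}
w^2|E|^2+w|\na Q|+w^2|\na^2Q|\le C_*Q .
\end{equation}
Differentiating the definition of $Q$ twice, we find
\[
-\tfrac12\na^2Q=\na_{\na u}E+E+E^2+O\big(r^2(1+|E|)\big).
\]
Hence $|\na_{\na u}E+E|\le Cw^{-2}Q$.

Let $k=2+2C_*+4C_*^2$. The function $G=w^k|E|/Q$ is continuous on $\overline\Om$ and vanishes on $\Ga$. Consider a point where it has a positive maximum. If $Q\ge1/4$ there, then $G\le C$ by \eqref{eq:interior}. Otherwise $|\na u|^2+2w\ge1/2$ by \eqref{eq:Q}, so $|\na u|\ge1/2$ or $w\ge1/8$. In both cases
\[
C_*\frac{|\na u|}w\le\frac12+k\frac{|\na u|^2}w .
\]
Differentiating $\log G$ along $-\na u$, we get
\[
0\ge k\frac{|\na u|^2}{w}+1-\frac{CQ}{w^2|E|}-C_*\frac{|\na u|}{w}\ge\frac12-\frac{CQ}{w^2|E|}.
\]
Again $G\le C$.
\end{proof}

\begin{cor}\label{cor:L1}
There is $\sigma\in(0,1)$ such that $r\,m_1(A)\le Cr^\sigma m(A^r)$ for every compact set $A$.
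\end{cor}

\begin{proof}
Let $\chi=(1-\dist(\cdot,A)/r)^+$, $0<\varepsilon<1/8$, and $D=\{x\in\Om:|u|<\varepsilon r^2\}$. Testing $\Delta u=N$ with $\chi\min\{|u|,\varepsilon r^2\}$ gives $\int_D\chi|\na u|^2\le C\varepsilon r^2|\Om\cap A^r|$. On $D$ we have $r^2\le2|\na u|^2+Cr^2Q$ by \eqref{eq:Q}. Therefore
\begin{equation}\label{eq:layer}
|D\cap A|\le C\varepsilon|\Om\cap A^r|+Cm(A^r).
\end{equation}
By \eqref{eq:mlower} and the Cauchy--Schwarz inequality, $r\int_{D\cap A}|E|\le C(\varepsilon+r^2)^{1/2}m(A^r)$. By Lemma \ref{lem:feedback}, $r\int_{(\Om\cap A)\setminus D}|E|\le Cr\varepsilon^{-k}m(A)$. We choose $\varepsilon=r^{1/(k+1)}$ and $\sigma=1/(2k+2)$.
\end{proof}

\section{Positivity of the tension}\label{sec:positivity}

In this section we prove the following directional version of the Heintze--Karcher inequality.

\begin{thm}\label{thm:positive}
Let $\tau=\sigma/2$. For every Lipschitz field $B$ of positive semidefinite symmetric $2$-tensors,
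\[
\cT(B)\ge-Cr^\tau\,\|B\|_{C^{0,1}}\;m\big((\supp B)^{Cr^\tau}\big).
\]
\end{thm}

We first treat one direction. Fix $p\in M$ and a unit vector $e\in T_pM$. Let $(y,t)\in\RR^{N-1}\times\RR$ be Fermi coordinates around the hypersurface $\exp_p(e^\perp)$, centred at $p$. Thus $g=dt^2+g_t$, and the volume element is $\om\,dy\,dt$. We extend $e$ as $\na t$, and a prime denotes $\na_e$. Set
\[
S=\na^2t,\qquad\theta=\tr S,\qquad\cR=\mathrm{Rm}(\cdot,e)e,\qquad\Ric_{ee}=\tr\cR .
\]
Then $\om'=\theta\om$, $S'=-S^2-\cR$ and $u''=1+E_{ee}$.

For small $\rho$, let $U=\{|y|\le3\rho,\ |t|\le3\rho\}$. Since $S(p)=0$, we may fix $\ka=C\rho$ with $N|S|\le\ka$ in $U$. For a vector $X$, let $X^\perp=X^i\partial_{y^i}$ be its part orthogonal to $e$, and put $\widehat X=\om\,(X^i)\in\RR^{N-1}$. If $X\perp e$, then $\om\dv X=\dv_y\widehat X$. For $\xi\in\RR^{N-1}$, let $|\xi|_t$ be the length of the vector $X\perp e$ at $(y,t)$ with $\widehat X=\xi$. By the choice of $\ka$,
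\begin{equation}\label{eq:distortion}
e^{-\ka|t-s|}\,|\xi|_t\le|\xi|_s,\qquad|\lan g_\Ga,S\ran|\le\ka .
\end{equation}

On $\Ga$, write $v=\nu^\perp$ and $W=(1-|v|^2)^{-1/2}$. Suppose that $\Ga$ is locally a graph $t=z_+(y)$ above $\Om$, or a graph $t=z_-(y)$ below $\Om$. Its area element is $W\om\,dy$, and the first variation of $\int W\om\,dy$ gives
\begin{equation}\label{eq:graph}
dz_\pm=\mp Wv^\flat,\qquad\dv_y\big[\widehat\nu(y,z_\pm(y))\big]=\om\big[(N-1)\cM\mp W\lan g_\Ga,S\ran\big].
\end{equation}
We shall also use the inequality
\begin{equation}\label{eq:elementary}
(s_+-s_-)\big(a_+h(s_+)-a_-h(s_-)\big)\ge-|a_+-a_-|,\qquad h(s):=\frac s{\sqrt{1-s^2}},
\end{equation}
for $a_\pm\ge0$ and $s_\pm\in[0,1)$. Indeed, we may assume $s_+\ge s_-$. The left-hand side is then at least $(s_+-s_-)(a_+-a_-)h(s_-)$, and $(1-s)h(s)\le1$.

\begin{lem}\label{lem:chords}
Let $r<\rho^2$, and let $\beta:M\to[0,1]$ be Lipschitz and supported in $\{|y|\le\rho,\ |t|\le\rho\}$. Then
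\[
\cT(\beta\,dt^2)\ge-C\rho\,m(U)-Cr\int_\Om|\na\beta| .
\]
\end{lem}

\begin{proof}
We divide the proof into five steps.

\textbf{Step 1: general position.} If $\Om_n\to\Om$ smoothly, then $\Om_n$ is $r_n$-admissible with $r_n\to r$, and the torsion functions converge in $C^2$ up to the boundary. The inequality passes to the limit, so we may perturb $\Ga$.

Let $\pi(y,t)=y$. By the multijet transversality theorem \cite[Chapter II, Theorem 4.13]{GG}, we may assume that two sets lie in countably many submanifolds of dimension at most $N-3$: the critical points of $\pi|_{\Ga\cap U}$ that are not folds, and the pairs of distinct critical points with the same image. Let $\cC$ be the set of critical values, and $\cC_0\subset\cC$ the set of values of these two exceptional kinds. Both are closed, because $\pi$ is injective on the critical set near a fold. Hence
\[
\mathcal N:=\pi^{-1}(\cC_0)\cup\big(\Ga\cap\pi^{-1}(\cC)\big)
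\]
is closed in $U$, and $\cH^{N-1}(\mathcal N)=0$.

\textbf{Step 2: two vector fields.} A \emph{chord} is a component $c=\{y\}\times(z_-,z_+)$ of $\Om\cap(\{y\}\times(-3\rho,3\rho))$. The subscript $\pm$ denotes values at its end points. Let $\zeta$ be a smooth even cut-off, non-increasing on $[0,\infty)$, with $\zeta=1$ on $[0,2\rho]$, $\zeta=0$ on $[5\rho/2,\infty)$, and $\rho|\zeta'|+\rho^2|\zeta''|\le C$. Let $X=\frac{N-1}N\na u$, so that $|X|\le r$ and $\dv X=N-1$. For $(y,t)\in c$ with $|t|<2\rho$, define $V_+\perp e$ by
\[
\widehat V_+(y,t)=\zeta(z_+)\,e^{-\ka(z_+-t)}\,r\,\widehat\nu(y,z_+)+\int_t^{z_+}|\zeta'(s)|\,e^{-\ka(s-t)}\widehat X(y,s)\,ds .
\]
The first term is zero if $z_+=3\rho$. Define $V_-$ symmetrically, using $z_-$. By \eqref{eq:distortion}, $|V_\pm|\le r$. If $|z_\pm|<2\rho$, the integral vanishes, $|V_\pm|\le r|v_\pm|$ on the chord, and $V_\pm=rv_\pm$ at $z_\pm$.

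For $y\notin\cC$, formula \eqref{eq:graph} gives
\begin{equation}\label{eq:divV}
\begin{split}
\om\dv V_+={}&\zeta(z_+)e^{-\ka(z_+-t)}\om_+\Big[(N-1)r\cM+rW\big(\ka|v|^2-\lan g_\Ga,S\ran\big)\Big]_+\\
&+|\zeta'(z_+)|e^{-\ka(z_+-t)}\om_+\Big[W|v|^2\big(r-\tfrac{N-1}Nu_\nu\big)\Big]_+\\
&+(N-1)\int_t^{z_+}|\zeta'(s)|e^{-\ka(s-t)}\Big(\om-\tfrac1N(\om u')'\Big)ds ,
\end{split}
\end{equation}
where the square brackets are evaluated at $z_+$. The formula for $V_-$ is symmetric, with $+\lan g_\Ga,S\ran$. By \eqref{eq:distortion}, $W(\ka|v|^2\mp\lan g_\Ga,S\ran)\ge-\ka/W\ge-\ka$. The second line is non-negative. After an integration by parts, the term with $(\om u')'$ is $O(r/\rho)=O(\rho)$. Hence
\begin{equation}\label{eq:divlower}
\dv V_\pm\ge N-1-C\rho>0\quad\text{a.e.}
\end{equation}

Next we check that the jumps of $V_+$ have a favourable sign. Let $(y_0,t)\in\Om\setminus\mathcal N$. The field $V_+$ is smooth near this point, unless the upward segment from it first meets $\Ga$ at a fold $(y_0,t_0)$ with $t_0<3\rho$. In that case $\cC$ is a smooth hypersurface near $y_0$. Near the fold, $M\setminus\Om$ projects onto one side of $\cC$, which we call the shadow. Let $n$ be a conormal to $\cC$ pointing into the shadow. At the fold, $\nu^\flat$ is a positive multiple of $n$, so $\xi\cdot n\le|\xi|_{t_0}\,\widehat\nu\cdot n$ for all $\xi$. The field $V_+$ is continuous up to $\pi^{-1}(\cC)$ from each side, and the limit of $\widehat V_+$ from the shadow minus its limit from the other side is
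\[
e^{-\ka(t_0-t)}\big(r\zeta(t_0)\,\widehat\nu(y_0,t_0)-\xi\big).
\]
Here $\xi$ collects the contributions from beyond $t_0$, and $|\xi|_{t_0}\le r\zeta(t_0)$ by \eqref{eq:distortion}. The jump therefore has non-negative product with $n$, and adds a non-negative measure to the distributional divergence. The same holds for $V_-$.

Both fields are smooth up to $\Ga\setminus\mathcal N$. As $\cH^{N-1}(\mathcal N)=0$, there are cut-offs that vanish near $\mathcal N$, tend to $1$ elsewhere, and have gradients tending to $0$ in $L^1$. Since $V:=\frac12(V_++V_-)$ satisfies $|V|\le r$, the divergence theorem and Fatou's lemma give
\begin{equation}\label{eq:gauss}
\int_\Ga\beta\lan V,v\ran\ge\int_\Om\beta\dv V-r\int_\Om|\na\beta|,
\end{equation}
where $\dv V$ is the pointwise divergence.

We now introduce two correction terms,
\[
Y=2\ka|u'|(\na u)^\perp,\qquad\Phi=\big(r^2+(N-1)u\big)\Ric_{ee}-\lan\cR\na u,\na u\ran-2\ka(N-1)|u'| .
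\]
For a chord $c$ with $y\notin\cC$ whose closure meets $\supp\beta$, let $\ell=z_+-z_-$ and
\begin{gather*}
J_c=\sum_\pm\big[\beta\om W\lan rv-V-Y,v\ran\big]_\pm+\int_c\beta\,(\dv V-N+1-\Phi)\,\om\,dt,\\
m_c=\int_c(|E|^2+Q)\,dt+r\sum_\pm W_\pm Q_\pm ,
\end{gather*}
where the sums run over the end points on $\Ga$. We claim that
\begin{equation}\label{eq:claim}
J_c\ge-C\rho\,m_c-Cr\osc_c\beta .
\end{equation}
If $\int_c|E|\,dt\le\ell/10$, then integrating $u''=1+E_{ee}$ gives $\ell\le5r$. Both end points then lie on $\Ga$, and $|z_\pm|<2\rho$. We call $c$ \emph{regular} if $\int_c|E|\,dt\le\ell/10$ and $Q_\pm\le1/2$.

\textbf{Step 3: chords that are not regular.} Either $\int_c|E|^2dt\ge\ell/100$, or $\ell\le5r$ and $m_c\ge r/2$. So $\ell\le Cm_c$. By \eqref{eq:divlower} and $|\Phi|\le C\rho$, the integral in $J_c$ is at least $-C\rho m_c$.

At an end point on $\Ga$ we have $u_\nu/W=|u'|\le\ell+\int_c|E|\,dt\le Cm_c$. Indeed, either $u'$ vanishes somewhere on $c$, or the other end point is not on $\Ga$ and $\ell\ge2\rho$. Also $r^3W\le m_c$. Multiplying, we get $u_\nu^4\le8r^3u_\nu\le Cm_c^2$. Thus $W|\lan Y,v\ran|\le2\ka u_\nu^2\le C\rho m_c$.

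If $|z_\pm|<2\rho$, then $\lan rv-V,v\ran_\pm\ge\frac r2|v_\pm|(|v_\pm|-|v_\mp|)$. By \eqref{eq:elementary}, the remaining terms of $J_c$ add up to at least
\[
-\tfrac r2|\beta_+\om_+-\beta_-\om_-|\ge-Cr\osc_c\beta-C\rho\ell .
\]
If, say, $z_+\ge2\rho$, then $\beta_+=0$. The term at $z_-$, if present, is at least $-\frac r2\beta_-\om_-(1-|v_-|)h(|v_-|)\ge-Cr\osc_c\beta$. This proves \eqref{eq:claim} for these chords.

\textbf{Step 4: regular chords.} Let
\[
a=\frac1\ell\int_c|E|\,dt+Q_++Q_-+r .
\]
The subscript $0$ now denotes values at the midpoint $t_0$ of $c$, where we also evaluate the curvature. We identify vectors along $c$ by parallel transport, and put $\bar v=v_+$. The function $u'-(t-t_0)$ has mean zero on $c$, so it is bounded by $\int_c|E|\,dt$. Moreover $((\na u)^\perp)'=(Ee)^\perp$, and at the end points $u_\nu=r(1+O(a))$ and $u_\nu\ge r/2$. Therefore $r/C\le\ell W_\pm\le Cr$, and
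\begin{equation}\label{eq:regular}
\begin{gathered}
u'=t-t_0+O(\ell a),\qquad u=\tfrac12(t-t_0)^2-\tfrac18\ell^2+O(\ell^2a),\\
\ell W_\pm=2r(1+O(a)),\qquad(\na u)^\perp=r\bar v+O(ra),\qquad v_-=\bar v+O(a).
\end{gathered}
\end{equation}
In particular $2r^2a\le\ell a^2+r^4/\ell\le Cm_c$. We may thus work modulo $O(\rho r^2a+r\osc_c\beta)$, and we write $\simeq$ for equality modulo such terms. They include all terms that are $O(\rho r^3)$ or $O(r^3a)$.

Consider first the integral in $J_c$. By \eqref{eq:divV},
\[
\om\dv V_\pm\ge e^{-\ka|z_\pm-t|}\om_\pm\Big[N-1+rW\big(\ka|v|^2\mp\lan g_\Ga,S\ran\big)\Big]_\pm .
\]
The right-hand side is $O(r/\ell)$, so after inserting it we may replace $\beta$ by $\beta_0$. Let $\eta=\int_ce^{-\ka|z_\pm-t|}dt=\ell-\frac12\ka\ell^2+O(\rho^2\ell^3)$. The trapezoidal rule and $\om''=-\Ric_{ee}\,\om+O(\rho^2)$ give
\[
\frac\eta2(\om_++\om_-)-\int_c\om\,dt\simeq-\om_0\Big(\frac{\ka\ell^2}2+\frac{\ell^3}{12}\Ric_{ee}\Big).
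\]
We have $\frac12\eta rW_\pm\om_\pm=r^2\om_0(1+O(a))$ and $\lan g_\Ga,S\ran=\theta-\lan Sv,v\ran=O(\rho)$. Using $S'=-S^2-\cR$, we get
\[
\frac{\eta r}2\sum_\pm\Big[\om W\big(\ka|v|^2\mp\lan g_\Ga,S\ran\big)\Big]_\pm\simeq\om_0r^2\Big(2\ka|\bar v|^2+\ell\,\Ric_{ee}-\ell\lan\cR\bar v,\bar v\ran\Big).
\]
By \eqref{eq:regular},
\[
\int_c\Phi\,\om\,dt\simeq\om_0\Big(r^2\ell\,\Ric_{ee}-r^2\ell\lan\cR\bar v,\bar v\ran-(N-1)\frac{\ell^3}{12}\Ric_{ee}-(N-1)\frac{\ka\ell^2}2\Big).
\]
Set $\Xi=\ka\beta_0\om_0r^2|\bar v|^2$. By the last three formulas, the integral in $J_c$ is at least $2\Xi$, up to admissible errors. Since $W\lan Y,v\ran=2\ka u_\nu^2|v|^2$ on $\Ga$, the terms with $Y$ contribute $\simeq-4\Xi$.

With $\xi_\pm=\widehat\nu_\pm$ and $\alpha_\pm=\beta_\pm W_\pm v_\pm^\flat$, written in coordinates, the remaining terms of $J_c$ are exactly
\[
\frac r2(1-e^{-\ka\ell})(\xi_-\cdot\alpha_++\xi_+\cdot\alpha_-)+\frac r2(\xi_+-\xi_-)\cdot(\alpha_+-\alpha_-).
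\]
The first summand is $\simeq2\Xi$. For the second, note that $\om$, $g_t$ and the coordinates of parallel unit fields vary by $O(\rho\ell)$ along $c$. Hence, at the midpoint,
\[
\xi_+-\xi_-=\om_0(v_+-v_-)+O(\rho\ell),\qquad\alpha_+-\alpha_-=(\beta_+W_+v_+-\beta_-W_-v_-)^\flat+O(\rho r).
\]
By \eqref{eq:regular}, the two leading terms are $O(a)$ and $O\big(\frac r\ell(a+\osc_c\beta)\big)$. So the second summand is
\[
\simeq\frac{r\om_0}2\lan v_+-v_-,\,\beta_+W_+v_+-\beta_-W_-v_-\ran\ge-Cr\osc_c\beta,
\]
by the Cauchy--Schwarz inequality and \eqref{eq:elementary}. Since $2\Xi-4\Xi+2\Xi=0$, \eqref{eq:claim} follows.

\textbf{Step 5: conclusion.} Let $\mathcal E=\rho\,m(U)+r\int_\Om|\na\beta|$. We sum \eqref{eq:claim} over the chords, integrate in $y$, and add \eqref{eq:gauss}:
\begin{equation}\label{eq:summed}
r\int_\Ga\beta|v|^2\ge\int_\Ga\beta\lan Y,\nu\ran+\int_\Om\beta\,(N-1+\Phi)-C\mathcal E .
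\end{equation}
Every Lipschitz field $G$ with $|G|\le Cr$ satisfies $\int_\Ga\beta\lan G,\nu\ran=\int_\Om\beta\dv G+O(\mathcal E)$. We have $\dv(\na u)^\perp=N-1-E_{ee}-\theta u'$ and $\na(u')=e+Ee+S\na u$. Using these and \eqref{eq:Q}, we find that, modulo $O(\rho(|E|^2+Q))$,
\begin{align*}
\dv Y&=2\ka(N-1)|u'|, & \dv(u\,\cR\na u)&=\lan\cR\na u,\na u\ran+u\,\Ric_{ee},\\
\dv(u\,\Ric_{ee}\na u)&=\big(r^2+(N+2)u\big)\Ric_{ee}, & \dv\big((\na u)^\perp+\theta ue\big)&=N-1-E_{ee}-u\,\Ric_{ee}.
\end{align*}
The first three formulas turn \eqref{eq:summed} into
\[
r\int_\Ga\beta|v|^2\ge\int_\Om\beta\,(N-1-2u\,\Ric_{ee})-C\mathcal E .
\]
The fourth gives $\int_\Ga\beta u_\nu|v|^2=\int_\Om\beta(N-1-E_{ee}-u\,\Ric_{ee})+O(\mathcal E)$. Subtracting, and recalling that $|v|^2=\lan g_\Ga,dt^2\ran$, we obtain $\cT(\beta\,dt^2)\ge-C\mathcal E$.
\end{proof}

For a fixed smooth $\beta$, the error $r\int_\Om|\na\beta|$ is too large. We make it small by composing with the centre map.

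\begin{proof}[Proof of Theorem \ref{thm:positive}]
Let $\rho=r^\tau$ and $Z(x)=\exp_x(-\na u(x))$. The vector $dZ(\xi)$ is the value at time $1$ of the Jacobi field with initial value $\xi$ and initial derivative $-\xi-E\xi$, along a geodesic of length at most $2r$. Hence $|dZ|\le C(|E|+r^2)$.

Let $b$ be supported in $B_{\rho/2}(p)$, with $0\le b\le C$ and $|\na b|\le C/\rho$. Put $\beta=b\circ Z$ on $\overline\Om$. Then
\[
|\beta-b|\le Cr/\rho,\qquad|\na\beta|\le C(|E|+r^2)/\rho .
\]
After extension to $M$ and division by a constant, $\beta$ is as in Lemma \ref{lem:chords}. That lemma, \eqref{eq:Tbounds} and Corollary \ref{cor:L1} give, for any of the Fermi coordinates $t$ centred at $p$,
\begin{equation}\label{eq:onedirection}
\cT(b\,dt^2)\ge-C\rho\,m(U)-C\frac r\rho\,m_1(B_\rho(p))\ge-C\rho\,m(B_{7\rho}(p)).
\end{equation}

Assume that $\|B\|_{C^{0,1}}=1$. Let $e_1,\dots,e_N$ be an orthonormal basis diagonalising $B(p)$. Let $t_I$ be the coordinates associated with the $N^2$ directions $e_i$ and $(e_i\pm e_l)/\sqrt2$, $i<l$. The tensors $dt_I^2$ span the symmetric tensors near $p$, and their sum at $p$ is $Ng$. So, for $C_2\rho\le1$, we can write $B+C_2\rho g=\sum c_Idt_I^2$ at $p$ with $C_2\rho/N\le c_I\le C$. Using a smooth right inverse of the map $(c_I)\mapsto\sum c_Idt_I^2$, we extend this decomposition to $B_\rho(p)$, with Lipschitz constants of the $c_I$ independent of $C_2$. If $C_2$ is fixed large enough, all $c_I$ are non-negative in $B_\rho(p)$.

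Let $0\le\chi\le1$ be supported in $B_{\rho/2}(p)$, with $|\na\chi|\le C/\rho$. By \eqref{eq:onedirection} and the first bound in \eqref{eq:Tbounds},
\[
\cT(\chi B)=\sum_I\cT(\chi c_I\,dt_I^2)-C_2\rho\,\cT(\chi g)\ge-C\rho\,m(B_{7\rho}(p)).
\]
We conclude by summing over a partition of unity on $\supp B$ made of such functions $\chi$, for which the balls $B_{7\rho}(p)$ have bounded overlap.
\end{proof}

\section{Proof of Theorem \ref{thm:balance}}\label{sec:balance}

From now on $\Ga_j$ condenses on $K$, and $u_j$, $m_j$, $\cT_j$ are the objects $u$, $m$, $\cT$ associated with $\Om_j$. By Lemma \ref{lem:P}, $\overline\Om_j\to K$ as well. Constants may depend on the test functions and sets under consideration, but not on $j$.

\begin{lem}\label{lem:limit}
Let $O\subset M$ be open, and let $\Lambda_j>0$ be such that $m_j/\Lambda_j$ is locally bounded in $O$. Along a subsequence, in the sense of distributions in $O$,
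\[
\frac{m_j}{\Lambda_j}\to m_\infty,\qquad\frac{r_j^2}{\Lambda_j}\mathbf 1_{\Om_j}\to\mu,\qquad\frac{2(N+2)}{\Lambda_j}\cT_j\to T .
\]
The limits are measures supported in $K$, $T$ is a tension, \eqref{eq:balance} holds in $O$, and $m_\infty\le C(\tr T+\mu)$.
\end{lem}

\begin{proof}
The first two limits exist by assumption and by \eqref{eq:mlower}. Let $B$ be a symmetric $C^1$ tensor field with compact support in $O$, and let $\chi\in C_c^\infty(O)$ be non-negative and equal to $1$ on $\supp B$. We apply Theorem \ref{thm:positive} to $\|B\|_\infty\chi g\pm B$. With \eqref{eq:Tbounds}, this gives
\[
|\cT_j(B)|\le C\Lambda_j\big(\|B\|_\infty+r_j^\tau\|B\|_{C^1}\big).
\]
So the third limit exists along a subsequence, and it is a measure. It is a tension by Theorem \ref{thm:positive}. Equation \eqref{eq:balance} is the limit of Theorem \ref{thm:identity}, because the right-hand side of \eqref{eq:mean} is $O(r_j\Lambda_j)$. The last assertion is the limit of \eqref{eq:reilly}, whose last term is $O(r_j^\sigma\Lambda_j)$ by Corollary \ref{cor:L1}.
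\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:balance}]
Note that $\int_{\Ga_j}(r_j-\partial_\nu u_j)=N\delta_j|\Om_j|$. By \eqref{eq:Qbdry}, and by \eqref{eq:trace} and \eqref{eq:reilly} with $\chi=1$,
\begin{equation}\label{eq:mass}
c\,|\delta_j||\Om_j|\le m_j(M)\le C\big(|\delta_j|+r_j^2\big)|\Om_j| .
\end{equation}
If $|\delta_j|/r_j^2\to\infty$ along a subsequence, we apply Lemma \ref{lem:limit} with $O=M$ and $\Lambda_j=m_j(M)$. Then $\mu=0$ and $m_\infty(M)=1$, so $T\ne0$. Otherwise we apply it with $\Lambda_j=r_j^2|\Om_j|$.
\end{proof}

\section{Proof of Theorem \ref{thm:barrier}}\label{sec:barrier}

The power of $r$ in Theorem \ref{thm:positive} allows us to localise by iteration.

\begin{lem}\label{lem:convex}
Let $O$ be open, and let $\phi$ be smooth near $\overline O$ with $\na^2\phi>0$. Let $a<a'<b'<b$, and suppose that $K\cap\partial O\cap\{a\le\phi\le b\}=\emptyset$. Write $m_j[s,s']=m_j(O\cap\{s\le\phi\le s'\})$. Then, for every $q>0$ and all large $j$,
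\[
m_j[a',b']\le C\big(m_j[b',b]+r_j^2|\Om_j\cap O|+r_j^q\big).
\]
If $\lan\na\phi,\na\Sc\ran<0$ on $\overline O$, the term $r_j^2|\Om_j\cap O|$ can be omitted.
\end{lem}

\begin{proof}
For large $j$, $\overline\Om_j$ avoids a fixed neighbourhood of $\partial O\cap\{a\le\phi\le b\}$. All fields below are cut off in that neighbourhood, which affects no integral. We drop the index $j$.

Let $a<s<s'\le a'$. Choose $\psi\in C_c^\infty((s,b))$ equal to $1$ near $[s',b']$ and monotone on each side of that interval. Let $\psi_-=\max\{-\psi',0\}$, which is smooth and supported in $(b',b)$. We write $\psi$ and $\psi_-$ also for their compositions with $\phi$. The field $X=\psi\na\phi$ satisfies
\begin{equation}\label{eq:convex}
\na X-c\,\psi g+C\psi_-g\ge0
\end{equation}
for some $c>0$.

We begin with a rough bound. By \eqref{eq:firstvar}, \eqref{eq:convex} and \eqref{eq:mlower}, $r\int_\Ga\psi\le C+Cr^{-2}m[b',b]$. Now use \eqref{eq:reilly} and \eqref{eq:trace} with $\chi=\psi^2$, and absorb the term $r|\na\chi||E|$ by Young's inequality. This gives
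\begin{equation}\label{eq:rough}
m[s',b']\le C+Cr^{-2}m[b',b].
\end{equation}

Next, we apply Theorem \ref{thm:positive} to the tensor in \eqref{eq:convex}. By Theorem \ref{thm:identity} and \eqref{eq:Tbounds},
\begin{equation}\label{eq:signed}
c\,\cT(\psi g)-\frac12\int_\Om\psi|u|\lan\na\phi,\na\Sc\ran\le Cm[b',b]+Cr^\tau m[s,b'].
\end{equation}
With \eqref{eq:reilly} and Corollary \ref{cor:L1}, this yields
\begin{equation}\label{eq:iterate}
m[s',b']\le Cm[b',b]+Cr^2|\Om\cap O|+Cr^\tau m[s,b'].
\end{equation}
Suppose that $\lan\na\phi,\na\Sc\ran<0$ on $\overline O$. Since $\cT(\psi g)\ge-Cr^\tau m[s,b]$, \eqref{eq:signed} bounds both $\cT(\psi g)$ and $\int_\Om\psi|u|$ by a multiple of its right-hand side. So \eqref{eq:iterate} holds without the middle term.

Fix $n$ with $n\tau\ge q+2$, and levels $a<s_0<\dots<s_n=a'$. We apply \eqref{eq:iterate} $n$ times, and then \eqref{eq:rough} with $s'=s_0$.
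\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:barrier}]
Suppose that $\lan\na\phi,\na\Sc\ran(p)<0$. Replace $\phi$ by $\phi-\phi(p)-\varepsilon\dist(\cdot,p)^2$ with $\varepsilon>0$ small, and let $O$ be a small ball centred at $p$. Then $\na^2\phi>0$ and $\lan\na\phi,\na\Sc\ran<0$ on $\overline O$. Also $\phi\le0$ on $K\cap\overline O$, and $\phi<a$ on $K\cap\partial O$ for some $a<0$.

Apply Lemma \ref{lem:convex} with $a'=a/2$, $b'=1$, $b=2$ and $q=N+3$. Since $m_j[1,2]=0$ for large $j$, a fixed neighbourhood of $p$ has $m_j$-measure $O(r_j^{N+3})$. But $\Ga_j$ contains points converging to $p$, so this measure is at least $c\,r_j^{N+2}$ by \eqref{eq:density} and \eqref{eq:mlower}. This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm:curve} and Corollary \ref{cor:net}}\label{sec:curve}

\begin{proof}[Proof of Theorem \ref{thm:curve}]
In a thin tubular neighbourhood of $\ga$, let $d$ be the distance to $\ga$ and $s$ the parameter of the nearest point. For a compact interval $J\subset I$, let $m_j(J)$ be the mass of the part of the tube over $J$. By \eqref{eq:tube} and the inradius bound of Lemma \ref{lem:P}, the part of $\Om_j$ over $J$ lies in $\{d\le L_jr_j\}$ for large $j$. Its volume is therefore $O(r_j^{N-1})$.

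\textbf{Step 1: reduction to an equation on $\ga$.} Fix $J$ with non-empty interior. For large $A$, the two functions $e^{\pm s}+Ad^2$ have positive Hessian near any given compact subarc. We apply Lemma \ref{lem:convex} to each of them, with $[b',b]$ corresponding to an interval in the interior of $J$. This gives
\begin{equation}\label{eq:harnack}
m_j(J')\le C\big(m_j(J)+r_j^{N+1}\big)\qquad\text{for every compact interval }J'\subset I .
\end{equation}
So Lemma \ref{lem:limit} applies near $\ga$ whenever $\Lambda_j$ is comparable to $m_j(J)+r_j^{N+1}$.

Test \eqref{eq:balance} with $X=\chi\na(d^2/2)$. On $\ga$ this field vanishes, and $\na X$ is $\chi$ times the normal projection. Since $T\ge0$, we get $T=f\,\dot\ga\otimes\dot\ga$ for a non-negative measure $f$ on $I$. Then \eqref{eq:balance} becomes
\begin{equation}\label{eq:oncurve}
\na_{\dot\ga}(f\dot\ga)=-\mu\,\na\Sc\quad\text{in the sense of distributions on }I .
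\end{equation}

Suppose that $m_j(J)/r_j^{N+1}\to\infty$ along a subsequence, and take $\Lambda_j=m_j(J)$. Then $\mu=0$ and $m_\infty\neq0$, so $f\ne0$. By \eqref{eq:oncurve}, $f$ is a positive constant and $\ga$ is a geodesic.

Otherwise $m_j(J')=O(r_j^{N+1})$ for every $J'$. We then take $\Lambda_j=\frac12|B_1|r_j^{N+1}$, where $B_1$ is the unit ball of $\RR^N$. By \eqref{eq:tube}, $\mu=\Theta\,ds$ with $\Theta$ bounded. Hence $f$ is a locally Lipschitz function and \eqref{eq:chain} holds. It remains to estimate $\Theta$.

\textbf{Step 2: blow-up.} Rescale by $1/r_j$ around points $\ga(s_j)$, with $s_j$ in a compact subset of $I$. The rescaled measures $r_j^{-N}m_j$ tend to zero. The functions $u_j/r_j^2$, extended by zero, are uniformly Lipschitz. A subsequence therefore converges locally uniformly to some $u_\infty\le0$ on $\RR^N$, and smoothly on $\{u_\infty<0\}$. On this set $\na^2u_\infty$ is the identity, and $|\na u_\infty|^2=1+2u_\infty$ by \eqref{eq:Q}. So $\{u_\infty<0\}$ is a union of disjoint unit balls. By \eqref{eq:layer}, the rescaled domains converge to it in $L^1_{\rm loc}$.

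For a cut-off $\chi\ge0$ we have, in the rescaled picture,
\[
\int_{\Ga_j}\chi\le\int_{\Om_j}\dv(\chi\na u_j)+C\int\chi\,dm_j .
\]
The right-hand side tends to zero if $\chi$ is supported away from the closed balls. By \eqref{eq:density}, every limit point of the rescaled hypersurfaces lies in one of the closed balls.

\textbf{Step 3: counting the balls.} Fix $J'$, and suppose that the normal discs of the tube at two parameters $s'<s''$ in $J'$ both miss $\Ga_j$. For large $j$, the part of $\Ga_j$ between them is a proper open and closed subset of $\Ga_j$, and hence it is empty. Since $\Ga_j\to K$, this forces $s''-s'\to0$. Along a subsequence, the discs that miss $\Ga_j$ thus accumulate at no more than one point $s_*\in J'$.

In a blow-up with $s_j$ staying away from $s_*$ and from the end points of $J'$, every hyperplane orthogonal to the axis meets one of the closed balls. The balls therefore fill a volume of at least $(D/2-2)|B_1|$ in any slab of width $D$ orthogonal to the axis. If $L_j\to1$, their centres lie on the axis, and this volume is at most $(D/2+2)|B_1|$. As the sequence $s_j$ is arbitrary, the same bounds hold for the rescaled $\Om_j$, up to an error $o(1)$ that is locally uniform in $s_j$. We sum over consecutive slabs of width $Dr_j$, and let first $j$ and then $D$ tend to infinity. This gives $\Theta\ge1$ a.e., with equality if $L_j\to1$.

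When $\Theta\equiv1$, the tangential part of \eqref{eq:chain} gives $f=c-\Sc$. Then \eqref{eq:chain} is the Euler--Lagrange equation of $\int(c-\Sc)\,ds$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:net}]
In case (i) of Theorem \ref{thm:balance}, take the tension given there and $\mu=0$. In case (ii), \eqref{eq:mass} and \eqref{eq:tube} give $m_j(M)=O(r_j^{N+1})$. We then apply Lemma \ref{lem:limit} on $M$ with $\Lambda_j=\frac12|B_1|r_j^{N+1}$. By \eqref{eq:tube}, $\mu$ has no atoms, and Steps 2 and 3 above apply on every edge. In both cases \eqref{eq:oncurve} holds on each open edge.

Let $p$ be a vertex, and let $\chi$ be a cut-off equal to $1$ near $0$. Test \eqref{eq:balance} with $X=\chi(x/\varepsilon)\,x$ in normal coordinates at $p$, and let $\varepsilon\to0$. We get $\tr T(\{p\})=0$. So $T$ is carried by the open edges, and \eqref{eq:oncurve} gives alternative (i) or (ii). Integrating by parts along the edges in \eqref{eq:balance}, we obtain $\sum_if_i(0)\dot\ga_i(0)=0$.

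Finally, let $p=\ga(0)$ be a free end, and let $\lan\xi,\dot\ga(0)\ran<0$. Any $\phi$ with $\na\phi(p)=\xi$ and $\na^2\phi(p)>0$ has a local maximum on $K$ at $p$. By Theorem \ref{thm:barrier}, $\lan\xi,\na\Sc(p)\ran\ge0$ for all such $\xi$. This is the last assertion.
\end{proof}

\end{document}
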